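\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bbm,enumitem,natbib,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ind}{\mathbbm{1}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CLWE}{\mathrm{CLWE}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal polynomial-time linear regression with unimodal errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For linear regression with $n$ observations, $d$ covariates and unimodal errors, we determine how accurately the coefficients can be estimated in polynomial time, in the worst case over symmetric designs with balanced leverage. Up to polylogarithmic factors in the sample size, the answer is the largest $s$ for which the error distribution, convolved with $N(0,s^2)$, has Fisher information at most $d/(ns^2)$. The lower bound holds for each unimodal distribution separately and against all polynomial-time algorithms, assuming the subexponential hardness of the lattice-based continuous learning with errors problem. It is matched by a multiscale procedure that requires no sub-Gaussian or small-ball condition on the design, and no knowledge of the error distribution when this is log-concave or a scale mixture of Gaussians. As an example, when some responses are noiseless and the rest have standard Gaussian errors, about $d^{3/4}n^{1/4}$ noiseless responses are necessary and sufficient for efficient recovery. Under our hardness assumption, this confirms a threshold conjectured by Compton and Schramm, for worst-case designs and for Gaussian designs of polylogarithmic dimension.
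\end{abstract}

\section{Introduction}

When the errors in a linear model are far from Gaussian, least squares can be improved upon considerably, but the likelihood that would deliver the improvement is usually not concave. The traditional response is to restrict attention to convex loss functions. Within this class, \citet{feng2024} identified the loss of smallest asymptotic variance for a fixed error density and showed that it can be learnt from data. Convexity, however, is only a sufficient condition for tractability. It leaves open the underlying question: for a given error distribution, how accurate can \emph{any} computationally efficient estimator be?

Suppose that we observe independent copies $(X_1,Y_1),\dotsc,(X_n,Y_n)$ of a pair satisfying
\begin{equation}
\label{eq:model}
Y = X^\top\beta_0 + \varepsilon,
\end{equation}
where $X$ takes values in $\R^d$ and is independent of $\varepsilon \sim P$. If $d$ and $P$ are fixed and $P$ has finite Fisher information, then adaptive one-step estimators are asymptotically efficient \citep{stone1975,bickel1982}, and convexity costs at most a constant factor in typical examples. Matters are different when $P$ has features on several scales. Consider $P = \alpha\delta_0 + (1-\alpha)N(0,1)$ with Gaussian covariates, which \citet{compton2026} call \emph{planted linear regression}. Exhaustive search recovers $\beta_0$ once the number $\alpha n$ of noiseless responses is of order $d$. These authors showed that convex $M$-estimators need $\alpha n \gtrsim (dn)^{1/2}$, gave a polynomial-time method that needs roughly $d^{3/4}n^{1/4}$, and conjectured that the latter cannot be improved. Thus neither the Fisher information nor its convex counterpart appears to describe what is computationally possible.

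Our aim is to answer the question above for every unimodal $P$. Write $p_s$ for the density of $P * N(0,s^2)$ and $i(p_s) := \int_\R (p_s')^2/p_s$ for its Fisher information, and define
\begin{equation}
\label{eq:radius}
\I_P(s) := s^2\,i(p_s), \qquad \rho_P(h) := \sup\{s > 0 : \I_P(s) \leq h\},
\end{equation}
where $\sup\emptyset := 0$. We call $\rho_P(h)$ the \emph{critical radius}. If a current estimate has error $s$, then its residuals resemble a sample from $p_s$, and a scoring step based on $p_s$ has squared error about $d/\{n\,i(p_s)\}$. This is an improvement exactly when $\I_P(s) > d/n$, so such an iteration stalls at $\rho_P(d/n)$. The function $\I_P$ need not be monotone, and far more information may be available at finer scales. Our main result (Corollary~\ref{cor:main}) is that no efficient algorithm can reach it. Under a standard type of lattice assumption,
\begin{equation}
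\label{eq:informal}
\rho_P\Bigl(\frac{d}{n\log^C n}\Bigr) \;\leq\; \text{minimax error of polynomial-time estimators} \;\leq\; \rho_P\Bigl(\frac{d\log^C n}{n}\Bigr)
\end{equation}
for every unimodal $P$, which may depend on $n$, and every $d \geq \log^C n$. Here the worst case is over $\beta_0$ and over symmetric designs whose leverages are of order $d/n$, and the data are recorded to polynomially fine precision.

After studying the critical radius in Section~\ref{sec:radius}, we prove the upper bound in Section~\ref{sec:estimation}. Our procedure passes through a decreasing sequence of scales. At each one it learns a score-like function from the residuals by dynamic programming and takes a scoring step. The difficulty with a general design is that a step controls the fitted values only on average, while the next score function is informative only about fitted values that are individually accurate. We overcome this by injecting Gaussian noise and proving a dimension-free concentration inequality for the resulting Markov chain.

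The lower bound is the subject of Section~\ref{sec:hardness}. In the continuous learning with errors (CLWE) problem of \citet{bruna2021}, one observes linear measurements of a hidden vector modulo a small period. We show how to convert such measurements into a regression sample with a \emph{prescribed} error distribution, whenever $\I_P$ is small at the scale of the period. The key step, Lemma~\ref{lem:comb}, draws the period at random. This keeps the correct value of a measurement sharp, while its periodic copies are smeared into a density that hides beneath the smooth part of $P$. The hard design is a familiar one: a factor interacted with a small number of Gaussian covariates. For the standard Gaussian design our bound has $1/n$ in place of $d/n$, so it is tight in the sense of~\eqref{eq:informal} only when $d$ is polylogarithmic.

Proofs are collected in the appendix (Section~\ref{sec:appendix}).

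\subsection{Related work}

The closest work is that of \citet{compton2026}, which builds on results for location estimation by \citet{compton2024,compton2025}. For sub-Gaussian designs, they give polynomial-time estimators that are nearly optimal for symmetric log-concave errors, and nearly minimax over a class of heteroscedastic errors (which, unlike ours, need not be identically distributed). For mixtures of symmetric log-concave densities they give a statistically near-optimal estimator that is not efficient. Their conjecture is supported by a statistical query lower bound for planted linear regression. \citet{diakonikolas2025} proved a statistical query bound for the related model in which the non-zero errors are arbitrary. These lower bounds concern particular error distributions and a restricted class of algorithms. The computational limits of regression with heterogeneous errors are listed as an open direction by \citet{maleki2026}.

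The equation $s^2 i(p_s) = d/n$ is not new. It describes the optimal $M$-estimator for log-concave errors and Gaussian designs when $d/n$ tends to a positive constant \citep{bean2013}. In the same regime, equations of this type govern approximate message passing, and hence a class of first-order methods \citep{barbier2019,celentano2020}. \citet{gupta2022,gupta2023} used smoothed Fisher information to obtain finite-sample guarantees in location models. Our use of level sets of the score follows the reverse data processing arguments of \citet{pensia2023} and \citet{compton2025}. Propagating concentration along a contractive Markov chain is an idea of \citet{marton1996} and \citet{djellout2004}.

CLWE is a continuous form of the problem of \citet{regev2009}. It has been used to prove hardness of learning Gaussian mixtures \citep{bruna2021,gupte2022}, periodic neurons \citep{song2021} and sparse linear regressions \citep{gupte2024}. \citet{diakonikolas2022} used lattices of random spacing in a related reduction for halfspaces with Massart noise. In our setting the model is linear, correctly specified and not sparse, and the error distribution is given in advance rather than designed for the reduction.

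\subsection{Notation}

We write $C,c$ for positive universal constants that may change between occurrences, and $C_\nu$ for a constant depending only on $\nu$. Throughout, $G \sim N(0,1)$ is independent of everything else, and $\phi_s$ is the $N(0,s^2)$ density. We set $\Sigma := \E(XX^\top)$ and $\norm{v}_\Sigma := (v^\top\Sigma v)^{1/2}$. A distribution is \emph{unimodal} if, apart from a possible atom at some point, it has a density that is increasing to the left of that point and decreasing to the right. A \emph{Gaussian scale mixture} is a translate of a mixture of $N(0,\sigma^2)$ distributions over $\sigma \geq 0$. The class of unions of at most $M$ intervals is denoted by $\A_M$.

For non-negative integrable functions, let $H(f,g) := \norm{f^{1/2} - g^{1/2}}_{L^2}$, with the usual extension to finite measures. Recall that $H^2$ is jointly convex and that $H(f+h,g+h) \leq H(f,g)$ for $h \geq 0$. For probability measures, $H^2$ is subadditive over products, and the total variation distance lies between $H^2/2$ and $H$.

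\section{The critical radius}
\label{sec:radius}

\subsection{Basic properties}

Let $W_s := \varepsilon + sG$, and define the standardised score
\[
\tau_s(w) := -\frac{s\,p_s'(w)}{p_s(w)} = \E(G \mid W_s = w).
\]
Then $\I_P(s) = \E\tau_s(W_s)^2 \in (0,1]$, so $\rho_P(h) = \infty$ for $h \geq 1$. Differentiating $\tau_s$ and $p_s^{1/2}$ shows that
\begin{equation}
\label{eq:basic}
s\,\tau_s'(w) = 1 - \Var(G \mid W_s = w) \leq 1, \qquad H\bigl(p_s(\cdot - u),p_s\bigr) \leq \frac{|u|}{2s}\,\I_P(s)^{1/2}.
\end{equation}

Unimodality enters our theory through two properties. The first is that most of $\I_P(s)$ can be captured by a union of intervals. For $M \geq 1$ and $\mu \in (0,1]$, let
\begin{equation}
\label{eq:S}
S_{M,\mu}(s) := \sup_{A \in \A_M}\frac{|\E(G\Ind_{\{W_s \in A\}})|}{\{\Pr(W_s \in A) + \mu\}^{1/2}}.
\end{equation}
We say that $P$ is \emph{$(M,\mu)$-simple} if for every $s > 0$, every $\lambda \geq \mu^{1/2}$ and each choice of sign, there exists $A \in \A_M$ with $A \subseteq \{\pm\tau_s > \lambda/2\}$ and $\Pr(\pm\tau_s(W_s) > \lambda,\,W_s \notin A) \leq \mu$.

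\begin{lemma}
\label{lem:simple}
Let $L \geq 10$ and $\mu \in [e^{-L/2},1]$.
\begin{enumerate}[label=(\alph*)]
\item Log-concave distributions are $(1,\mu)$-simple, Gaussian scale mixtures are $(3L,\mu)$-simple, and all unimodal distributions are $(4L/\mu,\mu)$-simple.
\item If $P$ is $(M,\mu)$-simple, then $\I_P(s) \leq CL\{S_{M,\mu}(s)^2 + L\mu\}$ for all $s > 0$.
\end{enumerate}
\end{lemma}

The second property is that when $\I_P(s)$ is small, almost all of $P$ lies in a component that is flat at scale $s$. Call $q \colon \R \to [0,\infty)$ a \emph{minorant} of $P$ if $\int_A q \leq P(A)$ for all Borel sets $A$, and define
\[
\vartheta_P(s) := \inf\{H^2(q,p_s) : q \text{ is a minorant of }P\}.
\]

\begin{lemma}
\label{lem:minorant}
If $P$ is unimodal, then $\vartheta_P(s) \leq 2L\,\I_P(s) + 16e^{-L}$ for all $s > 0$ and $L \geq 1$.
\end{lemma}

The remainder $P - q$ may be arbitrarily rough. It can therefore be highly informative about location, even though its mass is small.

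\subsection{Examples}

\begin{example}
If $P$ is fixed and has a density $p_0$ with $i(p_0) < \infty$, then $i(p_s) \nearrow i(p_0)$ as $s \searrow 0$. Hence $\rho_P(h) \sim \{h/i(p_0)\}^{1/2}$ as $h \to 0$, which is the classical rate. If $P$ is uniform on $[-1,1]$, then $\I_P(s) \asymp s \wedge 1$ and $\rho_P(h) \asymp h$ for small $h$.
\end{example}

\begin{example}
\label{ex:planted}
Let $P = \alpha\delta_0 + (1-\alpha)N(0,1)$ with $\alpha \leq 1/2$, so that $p_s = \alpha\phi_s + (1-\alpha)\phi_\sigma$ with $\sigma^2 = 1 + s^2$. We have $(p_s')^2/p_s \leq 4\alpha^2(\phi_s')^2/\phi_\sigma + 2(\phi_\sigma')^2/\phi_\sigma$, so
\begin{equation}
\label{eq:planted}
\I_P(s) \leq C(\alpha^2/s + s^2) \quad\text{for }s \leq 1.
\end{equation}
Conversely, $\I_P(s) \geq s^2/(1+s^2)$ by the Cram\'er--Rao inequality. On $[s,2s]$ we have $|p_s'| \geq c\alpha/s^2$ and $p_s \leq 1 + \alpha/s$, so also $\I_P(s) \geq c\alpha^2/(\alpha + s)$. Thus $\inf_{s > 0}\I_P(s) \asymp \alpha^{4/3}$. As $h$ increases through a multiple of $\alpha^{4/3}$, the critical radius jumps from zero to order $h^{1/2}$.
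\end{example}

\section{Attaining the critical radius}
\label{sec:estimation}

\subsection{Procedure}

We work under the following conditions, in which $\Lambda$ and $\nu \geq 1$ are known.
\begin{enumerate}[label=(A\arabic*)]
\item \label{a1} $\Sigma$ is invertible, $X^\top\Sigma^{-1}X \leq \Lambda$ almost surely, and $\norm{\beta_0}_\Sigma \leq n^\nu$.
\item \label{a2} Either $X \overset{d}{=} -X$ or $\varepsilon \overset{d}{=} -\varepsilon$.
\item \label{a3} One of the following holds: (i) $P$ is log-concave or a Gaussian scale mixture; (ii) $P$ is unimodal and $d \geq n^{1/2}$; (iii) $P$ is unimodal and we can draw samples from it.
\end{enumerate}
Necessarily $\Lambda \geq d$, and $\Lambda/n$ plays the role of the largest leverage. Sub-Gaussian designs satisfy~\ref{a1} with $\Lambda = O(d + \log n)$ after conditioning on an event of probability $1 - n^{-2}$. So do many sparse designs, such as balanced factorial layouts with $\Lambda = O(d)$. In cases (i) and (ii) of~\ref{a3}, the procedure does not use $P$.

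Let $L := 10\log n$ and $a_t := 2^{4-t}\Lambda^{1/2}n^\nu$, and let $T \geq 2$ be the least integer with $a_{T+1} \leq n^{-\nu}$. Divide the data into $2T^2$ batches of size $m := \lfloor n/(2T^2)\rfloor$. For universal constants $\eta$ (small) and $C_1,C_2$ (large), set
\[
\mu := \frac{C_1\Lambda L^2}{m}, \quad \theta := (C_2L^5\mu)^{1/2}, \quad M := \lceil 3\Lambda L\rceil, \quad s_t := \frac{L^{5/2}a_t}{\eta}, \quad \omega_t := \frac{a_t}{32\Lambda^{1/2}L}.
\]
No batch is used twice below.

\begin{enumerate}[leftmargin=0.55cm]
\item \textbf{Preprocessing}: If we rely on symmetry of the errors, multiply each pair $(X_i,Y_i)$ by an independent random sign. Compute the empirical second moment matrix $\hat\Sigma$ of one batch, and change coordinates by replacing each $X_i$ with $\hat\Sigma^{-1/2}X_i$. Set $\hat\beta^{(0)} := 0$, and perform Steps 2 and 3 for $t = 1,\dotsc,T$.

\item \textbf{Score selection}: On a new batch, form $W_i := Y_i - X_i^\top\hat\beta^{(t-1)} + s_tG_i$ with independent $G_i \sim N(0,1)$. For $A \in \A_M$, let
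\[
\hat D_A := \frac{1}{m}\sum_i G_i\Ind_{\{W_i \in A\}}, \qquad \hat\pi_A := \frac{1}{m}\sum_i \Ind_{\{W_i \in A\}}, \qquad \hat S_A := \frac{|\hat D_A|}{(\hat\pi_A + \mu)^{1/2}}.
\]
For each sign and each $\lambda \in \{2^j : j \in \Z,\,|j| \leq \log_2 n\}$, maximise $\pm\hat D_A - \lambda\hat\pi_A$ over $\A_M$. Among these maximisers, let $\hat A$ have the largest $\hat S_A$. If $\hat S_{\hat A} < \theta$, stop and output $\hat\beta^{(t-1)}$. Otherwise, define
\[
\psi_t(x) := \frac{s_t}{\hat D_{\hat A}}\int_{\hat A}\phi_{s_t}(w - x)\,dw.
\]
In case (iii) of~\ref{a3}, use $n^3$ draws from $P$ in place of the $m$ residuals, and take $M := \lceil 4L/\mu\rceil$.

\item \textbf{Noisy scoring}: Starting afresh from $b_0 := 0$, and using a new batch for each $j = 1,\dotsc,t$, compute
\begin{equation}
\label{eq:update}
b_j := b_{j-1} + \frac{1}{m}\sum_i X_i\,\psi_j(Y_i - X_i^\top b_{j-1}) + \omega_jZ_j,
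\end{equation}
where the $Z_j \sim N_d(0,I_d)$ are independent. Set $\hat\beta^{(t)} := b_t$.
\end{enumerate}
If the procedure never stops, it outputs $\hat\beta^{(T)}$. We write $\hat\beta$ for the output in the original coordinates. Each maximisation in Step~2 selects at most $M$ segments of largest total weight from the sorted $W_i$, which takes $O(mM)$ operations by dynamic programming. The total running time is therefore polynomial in $n$. Restarting in Step~3 makes $\psi_1,\dotsc,\psi_t$ independent of the data to which they are applied.

\subsection{Theoretical guarantees}

\begin{theorem}
\label{thm:upper}
Under \emph{\ref{a1}--\ref{a3}}, with probability at least $1 - 1/n$,
\[
\norm{\hat\beta - \beta_0}_\Sigma \leq \max\Bigl\{\rho_P\Bigl(\frac{C_\nu\Lambda\log^{10}n}{n}\Bigr),\,n^{-\nu}\Bigr\}.
\]
\end{theorem}

The bound is trivial unless the argument of $\rho_P$ is below one. By increasing $C_\nu$, we may therefore assume for the rest of this section, and in its proofs, that $n$ is large in terms of $\nu$, that $\Lambda \leq n$ and that $\mu \leq 1$. The proof has one ingredient for each of Steps~2 and~3. Say that a function $\psi$ with a bounded continuous derivative is \emph{admissible at radius $a$} if $\norm{\psi}_\infty \leq a/\mu$ and, for all $|u| \leq a$,
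\[
|\E\psi'(\varepsilon + u) - 1| \leq \frac{1}{10}, \qquad \E\psi(\varepsilon + u)^2 \leq \frac{a^2}{\mu}, \qquad \E\psi'(\varepsilon + u)^2 \leq \frac{1}{\mu}.
\]

\begin{proposition}
\label{prop:select}
Assume \emph{\ref{a3}}. Suppose that the residuals in Step~2 are $\varepsilon_i + u_i$, where the $u_i \in [-a_t,a_t]$ are independent, identically distributed and independent of the errors. Then with probability at least $1 - n^{-3}$, the step either returns a function that is admissible at radius $a_t$, or stops, in which case $\I_P(s_t) \leq CL^6\mu$.
\end{proposition}

\begin{proposition}
\label{prop:chain}
Suppose that $X \overset{d}{=} -X$, that $\norm{X}^2 \leq 2\Lambda$, that $0.9I_d \preceq \Sigma \preceq 1.1I_d$ and that $\norm{\beta_0} \leq 1.1n^\nu$. Let $\psi_j$ be deterministic and admissible at radius $a_j$ for $j \leq t$. Then with probability at least $1 - n^{-3}$, the error $v := \beta_0 - b_t$ of~\eqref{eq:update} satisfies $\norm{v}_\Sigma \leq a_{t+1}$ and $\Pr(|X^\top v| > a_{t+1} \mid v) \leq n^{-5}$, where $X$ is independent of $v$.
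\end{proposition}

The last conclusion allows the induction to continue, and it does not follow from a bound on $\norm{v}_\Sigma$ without a loss of $\Lambda^{1/2}$. To obtain it, we show that $v$ is spread over all directions. Its fluctuations in each direction are of order $\omega_t$, and symmetry prevents a bias from building up.

\begin{remark}
\label{rem:rounding}
Theorem~\ref{thm:upper} survives rounding of the responses to multiples of $\Delta \leq n^{-\nu-2}$, with failure probability $2/n$. Add independent $N(0,s_0^2)$ noise to each rounded response, where $s_0 := n^{-\nu}$. The resulting sample is within total variation distance $n^{1/2}\Delta/s_0 \leq 1/n$ of a sample from~\eqref{eq:model} with error distribution $P' := P * N(0,s_0^2)$, which inherits~\ref{a2} and~\ref{a3}. For $s \geq s_0$ we have $\I_{P'}(s) \geq \I_P\bigl((s^2 + s_0^2)^{1/2}\bigr)/2$, so $\rho_{P'}(h) \leq \max\{\rho_P(2h),s_0\}$.
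\end{remark}

\section{Computational lower bounds}
\label{sec:hardness}

\subsection{The hardness assumption}

For $k \in \mathbb{N}$ and $\sigma > 0$, the problem $\CLWE(k,\sigma)$ is to decide from independent pairs $(g,z)$, with $g \sim N_k(0,I_k)$, which of two hypotheses holds. Under the null, $z$ is uniform on $[0,1/k)$ and independent of $g$. Under the alternative,
\[
z = (g^\top w + \sigma G) \bmod 1/k,
\]
where $w$ is drawn once, uniformly from the unit sphere. The \emph{advantage} of a test is the difference between its rejection probabilities under the two hypotheses. Algorithms may be randomised and may receive advice, whose length counts towards the running time. As is usual for this problem, we suppress the discretisation of real numbers. We use either of the following assumptions.
\begin{enumerate}[label=(H\arabic*)]
\item \label{h1} There exists $\kappa \in (0,1/2)$ such that for all large $k$, no algorithm with running time $\exp(k^\kappa)$ has advantage $1/10$ for $\CLWE\bigl(k,\exp(-k^\kappa)\bigr)$.
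\item \label{h2} For every $b > 0$ and all large $k$, no algorithm with running time $k^b$ has advantage $1/10$ for $\CLWE(k,k^{-b})$.
\end{enumerate}
A polynomial-time algorithm for $\CLWE(k,k^{-b})$ would yield a polynomial-time quantum algorithm for approximating the shortest vector problem in worst-case lattices to within polynomial factors \citep{bruna2021}. \citet{gupte2022} gave a classical reduction from the learning with errors problem. Assumption~\ref{h1} is the counterpart of the subexponential form of that problem, with subexponential modulus-to-noise ratio, which is widely used in cryptography.

\subsection{Simulating a given error distribution}

The following lemma compares two experiments for a scalar parameter $t$. In the first we observe $t$ modulo a random period, and in the second we observe $t + \varepsilon$. It holds for every distribution $P$.

\begin{lemma}
\label{lem:comb}
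Let $s > 0$, let $q$ be a minorant of $P$, and put $\delta^2 := \I_P(s) + H^2(q,p_s)$. Let $N \in \mathbb{N}$ satisfy $N\delta \leq 1/100$, and let $a$ be uniform on $[s/2,s]$. There is a randomised map, not depending on $t$, that takes $(a,\,t \bmod a)$ to a real random variable whose distribution $Q_t$ satisfies
\[
H\bigl(Q_t,\,P(\cdot - t)\bigr) \leq 50N\delta \quad\text{whenever }|t| \leq Ns/2.
\]
\end{lemma}

The map is explicit. Let $R := P - q$ have total mass $|R|$, and let $z \in [-a/2,a/2)$ represent $t \bmod a$. With probability $(2N+1)|R|$, output $x + z + ja$, where $x \sim R/|R|$ and $j$ is uniform on $\{-N,\dotsc,N\}$. Otherwise, output a draw from the density proportional to $q$. For exactly one value of $j$ we have $z + ja = t$, and this reproduces the rough part $R(\cdot - t)$ without error. The other values of $j$ contribute a density, because $a$ is random.

For integers $k,B$ with $kB \leq d$, let $\mathsf{X}(k,B)$ denote the distribution of
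\[
X = \bigl(B^{1/2}\,\mathsf{e}_J \otimes g,\ g'\bigr) \in \R^d,
\]
where $J$ is uniform on $\{1,\dotsc,B\}$, $\mathsf{e}_J \in \R^B$ is a standard basis vector, and $g \in \R^k$ and $g' \in \R^{d-kB}$ are standard Gaussian, all independently. Thus each level of the factor $J$ has its own $k$ slopes, and $\Sigma = I_d$. When $B = 1$, this is the standard Gaussian design.

\begin{proposition}
\label{prop:reduction}
There exist universal $c_0,k_0 > 0$ such that the following holds. Let $k \geq k_0$, $kB \leq d \leq n$, $s > 0$, $r := k^{3/2}s$ and $\Delta \in (0,r]$, and suppose that
\[
\I_P(s) + \vartheta_P(s) \leq \frac{c_0B}{nk^3\log n}, \qquad \sigma \leq \frac{c_0\Delta}{nr}.
\]
Suppose that under the design $\mathsf{X}(k,B)$, an estimator $\tilde\beta$ based on $(X_i,\lfloor Y_i/\Delta\rfloor)_{i=1}^n$ satisfies $\Pr(\norm{\tilde\beta - \beta_0} \leq 4s) \geq 2/5$ whenever $\norm{\beta_0} = r$. Then $\CLWE(k,\sigma)$ can be solved with advantage $1/10$ by one call to $\tilde\beta$ and $O(n^C)$ further operations.
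\end{proposition}

\subsection{Main results}

Let $\mathsf{X}_k$ be the design $\mathsf{X}(k,\lfloor d/k\rfloor)$ conditioned on $\norm{g}^2 \vee \norm{g'}^2 \leq 4k$. It is symmetric. For large $k$ it has $I_d/2 \preceq \Sigma \preceq I_d$ and $\norm{X}^2 \leq 8d$, so it satisfies the design condition in~\ref{a1} with $\Lambda = 16d$. Given $\nu \geq 1$ and $b > 0$, call an estimator \emph{efficient} if it runs in time $n^b$ and sees the responses rounded to multiples of $n^{-\nu-2}$. It may be tailored to $P$ and to the design, and may draw samples from $P$.

\begin{theorem}
\label{thm:lower}
Assume \emph{\ref{h1}} and let $k := \lceil(\log n)^{2/\kappa}\rceil$, or assume \emph{\ref{h2}} and let $k := \lceil n^\epsilon\rceil$ for a fixed $\epsilon \in (0,1/2)$. Fix $\nu \geq 1$ and $b > 0$. For all large $n$, the following holds for every $d \in [k,n]$, every unimodal $P$, every $s \in [n^{-\nu},n^{\nu-1}]$ and every efficient estimator $\tilde\beta$.
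\begin{enumerate}[label=(\alph*)]
\item If $\I_P(s) \leq d/(nk^5)$, then under the design $\mathsf{X}_k$ there exists $\beta_0$ with $\norm{\beta_0}_\Sigma \leq n^\nu$ such that $\Pr(\norm{\tilde\beta - \beta_0}_\Sigma > 2s) > 1/2$.
\item If $\I_P(s) \leq 1/(nk^5)$, then the same conclusion holds under the design $N_d(0,I_d)$.
\end{enumerate}
Both statements hold for arbitrary $P$ if $\I_P(s)$ is replaced with $\I_P(s) + \vartheta_P(s)$.
\end{theorem}

To combine our bounds, let $\mathcal{R}_n(P)$ be the infimum of those $x > 0$ for which some efficient estimator satisfies $\Pr(\norm{\tilde\beta - \beta_0}_\Sigma \leq x) \geq 1/2$ for all symmetric designs and all $\beta_0$ obeying~\ref{a1} with $\Lambda = 16d$.

\begin{corollary}
\label{cor:main}
Assume \emph{\ref{h1}}, fix $\nu \geq 1$, and fix $b$ larger than a universal constant. There exists $K = K(\kappa)$ such that for all large $n$, all $d \in [\log^K n,n]$ and all unimodal $P$,
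\[
\rho_P\Bigl(\frac{d}{n\log^K n}\Bigr) \leq \mathcal{R}_n(P) \leq \rho_P\Bigl(\frac{d\log^K n}{n}\Bigr),
\]
provided that the left-hand side lies in $[2n^{-\nu},n^{\nu-1}]$. In cases \emph{(i)} and \emph{(ii)} of \emph{\ref{a3}}, the upper bound is attained without knowledge of $P$.
\end{corollary}

Thus, with a polylogarithmic factor more data, our procedure is at least as accurate in the worst case as any efficient estimator that knows $P$. The proviso only ensures that the critical radius lies between the numerical precision and the size of the parameter space. Under~\ref{h2}, the same argument gives the lower bound with $n^{5\epsilon}$ in place of $\log^K n$, up to a constant. Some condition on $d$ is unavoidable, because a search over a fine grid takes polynomial time when $d$ is fixed.

\begin{corollary}
\label{cor:planted}
Let $P = \alpha\delta_0 + (1-\alpha)N(0,1)$ with $\alpha \leq 1/2$. Assume \emph{\ref{h1}}, let $k := \lceil(\log n)^{2/\kappa}\rceil \leq d \leq n$, and let $n$ be large.
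\begin{enumerate}[label=(\alph*)]
\item If $\alpha n \geq C_\nu\Lambda^{3/4}n^{1/4}\log^8 n$, then for every design satisfying \emph{\ref{a1}}, we have $\norm{\hat\beta - \beta_0}_\Sigma \leq n^{-\nu}$ with probability at least $1 - 1/n$.
\item If $\alpha n \leq d^{3/4}n^{1/4}/k^5$, then under the design $\mathsf{X}_k$, every efficient estimator has error greater than $(d/n)^{1/2}/k^3$ with probability more than $1/2$ for some $\beta_0$.
\item If $\alpha n \leq n^{1/4}/k^5$, then under the design $N_d(0,I_d)$, every efficient estimator has error greater than $n^{-1/2}/k^3$ with probability more than $1/2$ for some $\beta_0$.
\end{enumerate}
\end{corollary}

In \emph{(b)}, the noiseless responses are of essentially no use, since least squares already has error of order $(d/n)^{1/2}$. The obstruction is computational. Indeed, under the Gaussian design and with precision $\Delta$, we have $\Pr(|\varepsilon + X^\top v| \leq 2\Delta) \leq 2\Delta/\norm{v}$. It follows from inequality~\eqref{eq:vc} below, applied to slabs, that maximising the number of residuals in $[-\Delta,\Delta]$ gives error $O(\Delta/\alpha)$ once $\alpha n \geq Cd\log n$. The same argument applies within each level of $\mathsf{X}_k$ when $k$ divides $d$.

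For polylogarithmic $d \geq k$, part \emph{(c)} is the finite-precision form of the conjecture of \citet{compton2026}, up to logarithmic factors. As they point out, hardness of planted linear regression also rules out a polynomial-time version of their adaptive estimator for mixtures of two log-concave densities.

\section{Discussion}

For unimodal errors, the accuracy attainable in polynomial time is determined by one function of the error distribution, and specifically by the coarsest scale at which this function falls below $d/n$. Convex $M$-estimation can be polynomially worse than this benchmark, and unrestricted estimation can be polynomially better.

Several questions remain. We have not shown that the standard Gaussian design is as hard as $\mathsf{X}_k$ when $d$ grows polynomially, so the conjecture of \citet{compton2026} is still open in that regime. For multimodal errors, Theorem~\ref{thm:lower} applies only through $\vartheta_P$, which can be large when $P$ has many narrow gaps. We also do not know whether~\ref{a2} can be removed, and we have made no attempt to optimise the logarithmic factors.

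\section{Appendix}
\label{sec:appendix}

\subsection{Proofs for Section~\ref{sec:radius}}

By rescaling, we take $s = 1$ in this subsection, and write $\tau := \tau_1$, $W := W_1$ and $\I := \I_P(1)$.

\begin{proof}[Proof of Lemma~\ref{lem:simple}]
\textit{(a)} By reflection, it suffices to treat the positive sign. If $P$ is log-concave, then so is $p_1$. Thus $\tau$ is increasing, and we take $A = \{\tau > \lambda\}$.

If $P$ is unimodal, then so is $p_1$ \citep{ibragimov1956}. Hence $\{\tau > 0\}$ lies to the right of the mode, where $p_1$ is decreasing. Let $A$ be the union of those components of $\{\tau > \lambda/2\}$ that contain a point $w$ with $\tau(w) > \lambda$ and $p_1(w) \geq e^{-L}$, and fix one such point in each. The set $\{\tau > \lambda\} \setminus A$ lies in a half-line to the right of the mode on which $p_1 \leq e^{-L}$. Its probability is therefore at most $\lambda^{-1}\int\tau p_1 = \lambda^{-1}\int|p_1'| \leq e^{-L}/\lambda \leq \mu$, where the integrals are over this half-line.

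By~\eqref{eq:basic}, each chosen point is at distance at least $\lambda/2$ from the left endpoint of its component. Between the two, $\log p_1$ decreases by at least $\lambda^2/4$. Since $p_1 \leq 1$, there are at most $4L/\lambda^2 \leq 4L/\mu$ components in $A$.

Now let $P$ be a Gaussian scale mixture, centred at zero without loss of generality. Then $\tau(w)/w$ is the posterior mean of the precision of $W$ given $W = w$. This is at most one, and is decreasing in $w > 0$. Thus each chosen point $w$ exceeds $\lambda$, and $\tau > \lambda/2$ on $[w/2,w]$, so consecutive chosen points differ by a factor of more than two. Moreover $w \leq 1/p_1(w) \leq e^L$. There are consequently at most $1 + \log_2(e^L/\lambda) \leq 3L$ components.

\medskip\noindent
\textit{(b)} We may assume that $\I \geq C'L^2\mu$ for a large universal constant $C'$. By Jensen's inequality,
\[
\E\bigl(\tau(W)^2\Ind_{\{|\tau(W)| > 2L^{1/2}\}}\bigr) \leq 2\,\E\bigl(\tau(W)^2 - 2L\bigr)_+ \leq 2\,\E(G^2 - 2L)_+ \leq 8e^{-L}.
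\]
The event $\{|\tau(W)| \leq \mu^{1/2}\}$ contributes at most $\mu$ to $\I$. At least half of $\I$ therefore comes from the range $\mu^{1/2} < |\tau(W)| \leq 2L^{1/2}$, which contains at most $CL$ dyadic levels. Hence there exist a sign and $\lambda \in [\mu^{1/2},2L^{1/2}]$ such that $x := \Pr(\pm\tau(W) > \lambda)$ satisfies $\lambda^2x \geq \I/(CL)$. In particular, $x \geq 2\mu$ when $C'$ is large. The corresponding set $A \in \A_M$ has $\Pr(W \in A) \geq x/2 \geq \mu$ and
\[
|\E(G\Ind_{\{W \in A\}})| = |\E(\tau(W)\Ind_{\{W \in A\}})| \geq \frac{\lambda}{2}\,\Pr(W \in A).
\]
It follows that $S_{M,\mu}(1)^2 \geq \lambda^2x/16 \geq \I/(CL)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:minorant}]
Take the mode to be zero, and let $p$ be the density of $P$ away from zero. Let $x := (2L)^{1/2}$, and let $\bar p$ be the density of $W$ conditional on $|G| \leq x$. Then $H^2(\bar p,p_1) \leq 2\,\Pr(|G| > x) \leq 4e^{-L}$. Define $q(y) := \bar p(y - x) \wedge \bar p(y + x)$. For $y > 0$, the value $\bar p(y + x)$ is an average of $p$ over $[y,y + 2x]$, so it is at most $p(y)$. Similarly, $\bar p(y - x) \leq p(y)$ for $y < 0$. Thus $q$ is a minorant, and by~\eqref{eq:basic},
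\[
H^2(q,p_1) \leq \sum_\pm H^2\bigl(\bar p(\cdot \pm x),p_1\bigr) \leq 4\Bigl(4e^{-L} + \frac{x^2\I}{4}\Bigr) = 16e^{-L} + 2L\I. \qedhere
\]
\end{proof}

\subsection{Proofs for Section~\ref{sec:estimation}}

We use the relative Vapnik--Chervonenkis inequality \citep[Theorem~5.1]{boucheron2005} in the following form. If a class of sets picks out at most $\mathcal{N}$ subsets of any $2m$ points, and $\Pr_m$ is the empirical measure of $m$ independent observations, then with probability at least $1 - \delta$, every set $E$ in the class satisfies
\begin{equation}
\label{eq:vc}
|\Pr_m(E) - \Pr(E)| \leq C\bigl\{(\Pr(E)V)^{1/2} + V\bigr\}, \quad\text{where }V := m^{-1}\log(8\mathcal{N}/\delta).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:select}]
Rescale so that $s_t = 1$ and $a := a_t = \eta L^{-5/2}$. Until the last paragraph, the constants $C$ do not depend on $\eta$, $C_1$ or $C_2$. For $A \in \A_M$, define
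\[
\psi_A(x) := \Pr(x + G \in A), \qquad \pi_A(u) := \E\psi_A(\varepsilon + u), \qquad N_A := (\pi_A(0) + \mu)^{1/2}.
\]
Then $\pi_A'(u) = \E(G\Ind_{\{\varepsilon + u + G \in A\}})$, so $S := S_{M,\mu}(1) = \sup_A|\pi_A'(0)|/N_A$. Note that $e^{-L} \leq \mu \leq \mu^{1/2}N_A$.

\emph{Stability of the slope.} Let $w := L^{-1/2}$. For $|u| \leq w$, we have $\psi_A(x + u) = \E(\Ind_{\{x + G \in A\}}e^{uG - u^2/2})$. Splitting according to whether $|G| \leq 3L^{1/2}$ gives $\psi_A(x + u) \leq e^3\psi_A(x) + e^{-L}$. Hence
\begin{equation}
\label{eq:mass}
N_A^2/25 \leq \pi_A(u) + \mu \leq 25N_A^2 \quad\text{for }|u| \leq w.
\end{equation}
Similarly, $\psi_A'(x) = \E(G\Ind_{\{x + G \in A\}})$ satisfies
\begin{equation}
\label{eq:deriv}
|\psi_A'| \leq 2L^{1/2}\psi_A + e^{-L}.
\end{equation}
Since $\A_M$ is invariant under translation, \eqref{eq:mass} implies that $|\pi_A'| \leq 5SN_A$ on $[-w,w]$.

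The $j$th derivative of $\pi_A$ is bounded by the $L^2$ norm $(j!)^{1/2}$ of the $j$th Hermite polynomial. Let $Q$ be the Taylor polynomial of $\pi_A'$ at zero of degree $\ell := \lceil L\rceil$. On $[-w,w]$, both $|\pi_A' - Q|$ and $|\pi_A'' - Q'|$ are at most $\{(\ell + 2)!\}^{1/2}w^\ell/\ell! \leq e^{-L}$. Markov's inequality for polynomials gives $\sup|Q'| \leq (\ell^2/w)\sup|Q|$ on this interval. Therefore $|\pi_A''| \leq 20L^{5/2}(S + \mu^{1/2})N_A$ there, and
\begin{equation}
\label{eq:slope}
|\pi_A'(u) - \pi_A'(0)| \leq 20\eta(S + \mu^{1/2})N_A \quad\text{for }|u| \leq a.
\end{equation}

\emph{Sampling error.} Apply~\eqref{eq:vc} with $\delta = n^{-4}$ to the pairs $(G_i,W_i)$ and the sets $\R \times A$ and $\{g : \pm g > y\} \times A$, for $y \geq 0$ and $A \in \A_M$. Here $\mathcal{N} \leq C(2m + 1)^{2M+1}$, so $V \leq CML/m \leq C\mu/C_1$. This bound on $V$ also holds in case (iii) of~\ref{a3}, where the sample size is $n^3$ and $M \leq nL$. We also work on the event that $\max_i|G_i| \leq 2L^{1/2}$. The two events together have probability at least $1 - n^{-3}$.

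We have $\E\hat\pi_A = \E\pi_A(u_1)$ and $\E\hat D_A = \E\pi_A'(u_1)$. For large $C_1$, it follows from~\eqref{eq:vc} and~\eqref{eq:mass} that $N_A^2/C \leq \hat\pi_A + \mu \leq CN_A^2$. Writing $g = \int_0^\infty(\Ind_{\{g > y\}} - \Ind_{\{-g > y\}})\,dy$ and integrating~\eqref{eq:vc} over $y \in [0,2L^{1/2}]$ gives $|\hat D_A - \E\hat D_A| \leq C(L\mu)^{1/2}N_A$. With~\eqref{eq:slope}, we obtain
\begin{equation}
\label{eq:uniform}
|\hat D_A - \pi_A'(u)| \leq C\bigl\{\eta S + (L\mu)^{1/2}\bigr\}N_A \quad\text{for all }A \in \A_M\text{ and }|u| \leq a.
\end{equation}

\emph{Optimisation error.} Let $A^*$ maximise $\hat S_A$, and suppose that $\hat S_{A^*} \geq \theta$. The ratio $|\hat D_{A^*}|/(\hat\pi_{A^*} + \mu)$ then lies in $[n^{-1/2},2L^{1/2}]$, so some $\lambda$ in our grid is between a quarter and a half of it. For this $\lambda$ and the sign of $\hat D_{A^*}$, the maximiser $A$ in Step~2 satisfies
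\[
|\hat D_A| \geq \lambda(\hat\pi_A + \mu) + \frac{|\hat D_{A^*}|}{2} \geq \bigl\{2\lambda|\hat D_{A^*}|(\hat\pi_A + \mu)\bigr\}^{1/2},
\]
whence $\hat S_A \geq \hat S_{A^*}/2^{1/2}$. In all cases, therefore, $\hat S_{A^*} \leq 2^{1/2}(\hat S_{\hat A} \vee \theta)$. By~\eqref{eq:uniform}, $S \leq C\{\hat S_{A^*} + \eta S + (L\mu)^{1/2}\}$, so for small $\eta$,
\begin{equation}
\label{eq:Sbound}
S \leq C(\hat S_{\hat A} \vee \theta).
\end{equation}

\emph{Conclusion.} Suppose that $\hat S_{\hat A} \geq \theta$, and write $\hat D := \hat D_{\hat A}$ and $\psi := \psi_{\hat A}/\hat D$. For $|u| \leq a$, \eqref{eq:uniform} and~\eqref{eq:Sbound} give $|\hat D - \pi_{\hat A}'(u)| \leq C(\eta + C_2^{-1/2})|\hat D|$. Thus $|\E\psi'(\varepsilon + u) - 1| \leq 1/10$ when $\eta$ is small and $C_2$ is large. By~\eqref{eq:mass} and~\eqref{eq:deriv},
\[
\E\psi(\varepsilon + u)^2 \leq \frac{C}{\theta^2}, \qquad \E\psi'(\varepsilon + u)^2 \leq \frac{CL}{\theta^2}, \qquad \norm{\psi}_\infty \leq \frac{1}{\theta\mu^{1/2}}.
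\]
Since $\theta^2 = C_2L^5\mu$, the function $\psi$ is admissible once $C_2 \geq C/\eta^2$.

Now fix $\eta$, $C_1$ and $C_2$. If instead the procedure stops, then $S \leq C\theta$. By Lemma~\ref{lem:simple}\emph{(a)}, $P$ is $(M,\mu)$-simple in each case of~\ref{a3}; in case (ii), this is because $4L/\mu \leq n/\Lambda \leq \Lambda$. Lemma~\ref{lem:simple}\emph{(b)} then yields $\I_P(1) \leq CL^6\mu$.
\end{proof}

The next lemma is the source of the dimension-free concentration in Proposition~\ref{prop:chain}.

\begin{lemma}
\label{lem:onestep}
Let $\xi_1,\dotsc,\xi_m$ be independent and identically distributed in $\R^d$, with $\norm{\xi_1} \leq \omega$ and $m\,\E(\xi_1\xi_1^\top) \preceq \omega^2I_d$. Let $Z \sim N_d(0,I_d)$ be independent of them. If $f$ is $1$-Lipschitz and $F := f(\sum_i\xi_i + \omega Z)$, then $\log\E e^{\lambda(F - \E F)} \leq 4\lambda^2\omega^2$ for $|\lambda| \leq 1/(2\omega)$.
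\end{lemma}

\begin{proof}
Let $h$ be $1$-Lipschitz and $\bar h(x) := \E h(x + \omega Z)$. For $\norm{\xi} \leq \omega$, a Gaussian change of measure gives
\[
\bar h(x + \xi) - \bar h(x) = \int_0^1\E\Bigl\{\xi^\top\nabla h(x + \omega Z)\exp\Bigl(\frac{y\,\xi^\top Z}{\omega} - \frac{y^2\norm{\xi}^2}{2\omega^2}\Bigr)\Bigr\}\,dy.
\]
The exponential has second moment at most $e$. By Cauchy--Schwarz, the square of the left-hand side is at most $e\,\E\{\xi^\top\nabla h(x + \omega Z)\}^2$. The gradient here does not depend on $\xi$, so
\begin{equation}
\label{eq:increment}
\E\{\bar h(x + \xi_1) - \bar h(x)\}^2 \leq e\,\omega^2/m.
\end{equation}

Consider the Doob martingale of $F$ obtained by revealing $\xi_1,\dotsc,\xi_m$ and then $Z$. For $i \leq m$, its $i$th value is $\bar h(\sum_{j \leq i}\xi_j)$, where $h(x) := \E f(x + \sum_{j > i}\xi_j)$. The $i$th increment is therefore bounded by $2\omega$, and has conditional variance at most $e\omega^2/m$ by~\eqref{eq:increment}. Since $e^x \leq 1 + x + x^2$ for $|x| \leq 1$, these increments contribute at most $e\lambda^2\omega^2$ in total to the logarithm of the moment generating function. The last increment contributes at most $\lambda^2\omega^2/2$, by Gaussian concentration.
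\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Let $[u]_j$ denote the projection of $u$ onto $[-a_j,a_j]$. We analyse an auxiliary Markov chain with $V_0 := \beta_0$, whose $j$th transition maps $v$ to
\begin{equation}
\label{eq:aux}
v - \frac{1}{m}\sum_{i=1}^m X_i\,\psi_j\bigl(\varepsilon_i + [X_i^\top v]_j\bigr) - \E\bigl\{X\bigl(X^\top v - [X^\top v]_j\bigr)\bigr\} - \omega_jZ_j.
\end{equation}
The true error $\beta_0 - b_j$ follows the same recursion without the projections and without the expectation term.

\emph{Contraction.} The mean of~\eqref{eq:aux} is $v - \E\{X\gamma(X^\top v)\}$, where $\gamma(u) := \E\psi_j(\varepsilon + [u]_j) + u - [u]_j$ has difference quotients in $[0.9,1.1]$. Apply the transition to $v$ and $v'$ with the same randomness. The difference of the results has mean $(I_d - \Gamma)(v - v')$ for a symmetric matrix $\Gamma$ with eigenvalues in $[0.81,1.21]$. By admissibility, the trace of its covariance is at most
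\[
\frac{2\Lambda}{m} \cdot \frac{\E\{X^\top(v - v')\}^2}{\mu} \leq 0.01\norm{v - v'}^2.
\]
As $0.21^2 + 0.01 \leq 1/16$, each transition contracts distances by a factor $1/4$ in $L^2$.

\emph{Mean.} Since $(X,\varepsilon) \overset{d}{=} (-X,\varepsilon)$, the result of applying~\eqref{eq:aux} to $-v$ is distributed as the negative of the result for $v$. The chain started from zero is therefore symmetric and has mean zero. By contraction, $\norm{\E V_j} \leq 4^{-j}\norm{\beta_0}$. Hence $|x^\top\E V_j| \leq a_{j+1}/4$ whenever $\norm{x}^2 \leq 2\Lambda$.

\emph{Fluctuations.} We claim that for every $1$-Lipschitz $f$,
\begin{equation}
\label{eq:mgf}
\log\E e^{\lambda\{f(V_j) - \E f(V_j)\}} \leq 6\lambda^2\omega_j^2 \quad\text{for }|\lambda| \leq 1/(2\omega_j).
\end{equation}
This is trivial for $j = 0$. Given $V_{j-1}$, the summands $\xi_i$ in~\eqref{eq:aux}, including the factor $1/m$, satisfy $\norm{\xi_i} \leq (2\Lambda)^{1/2}a_j/(m\mu) \leq \omega_j$ and $m\,\E(\xi_i\xi_i^\top) \preceq 1.1a_j^2I_d/(m\mu) \preceq \omega_j^2I_d$ for large $C_1$. Thus Lemma~\ref{lem:onestep} applies conditionally. Moreover, $\E\{f(V_j) \mid V_{j-1}\}$ is a $(1/4)$-Lipschitz function of $V_{j-1}$, and $\omega_{j-1} = 2\omega_j$. By induction, the left-hand side of~\eqref{eq:mgf} is at most $4\lambda^2\omega_j^2 + 6(\lambda/4)^2(2\omega_j)^2 \leq 6\lambda^2\omega_j^2$, as claimed.

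Apply~\eqref{eq:mgf} to $f(v) = x^\top v/(2\Lambda)^{1/2}$ with $\lambda = \pm 1/(2\omega_j)$, noting that $2\omega_j(2\Lambda)^{1/2} \leq a_{j+1}/(5L)$. Together with the bound on the mean, this shows that for an independent $X$ and all $y \geq 0$,
\[
\Pr\bigl(|X^\top V_j|/a_{j+1} > 1/4 + y\bigr) \leq 9e^{-5Ly}.
\]
Define $\Psi_j(v) := \E\{(1 + U^2)\Ind_{\{U > 1/2\}}\}$, where $U := |X^\top v|/a_{j+1}$. Integrating the tail bound gives $\E\Psi_j(V_j) \leq Ce^{-L} = Cn^{-10}$. Hence $\Psi_t(V_t) \leq n^{-5}$ with probability at least $1 - Cn^{-5}$. On this event, $V_t$ has both of the required properties.

\emph{Comparison with the true chain.} Start the $j$th transition of both chains at $v$. A projection is active for some $i$ with probability at most $m\Psi_{j-1}(v)$. The expectation term in~\eqref{eq:aux} has norm at most $(2\Lambda)^{1/2}a_j\Psi_{j-1}(v)$, and shifting $\omega_jZ_j$ by a vector $x$ changes its distribution by at most $\norm{x}/\omega_j$ in total variation. The two transitions are therefore within total variation distance $(m + 46\Lambda L)\Psi_{j-1}(v) \leq 2n\Psi_{j-1}(v)$. Coupling them step by step, we can make the chains agree up to time $t$ except with probability $CTn^{-9}$. The result follows.
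\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $\varepsilon$ is symmetric, then multiplying $(X,Y)$ by a random sign gives an instance of~\eqref{eq:model} with the same $\beta_0$, $P$ and $\Sigma$, and with a symmetric design. We may therefore assume that $X$ is symmetric. By the matrix Chernoff inequality \citep[Theorem~1.1]{tropp2012}, $0.95\Sigma \preceq \hat\Sigma \preceq 1.05\Sigma$ except with probability $2de^{-cm/\Lambda} \leq n^{-3}$. On this event, the conditions of Proposition~\ref{prop:chain} on $X$ and $\beta_0$ hold in the new coordinates, and $\norm{\cdot}_\Sigma$ is unaffected by the change.

The error of $\hat\beta^{(0)}$ satisfies the conclusions of Proposition~\ref{prop:chain} with $t = 0$, by~\ref{a1}. Suppose that the error $v$ of $\hat\beta^{(t-1)}$ satisfies them at level $t - 1$, and that $\psi_1,\dotsc,\psi_{t-1}$ are admissible. Conditionally on the past, the residuals in Step~2 equal $\varepsilon_i + [X_i^\top v]_t$ except with probability $n^{-4}$, so Proposition~\ref{prop:select} applies. (In case (iii) of~\ref{a3}, it applies with $u_i = 0$.) If $\psi_t$ is returned, then Proposition~\ref{prop:chain} applies conditionally on $\psi_1,\dotsc,\psi_t$, and completes the inductive step. Since $T \leq C_\nu\log n$, the total failure probability is at most $1/n$.

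If the procedure never stops, then its error is at most $a_{T+1} \leq n^{-\nu}$. If it stops at level $t$, then $\I_P(s_t) \leq CL^6\mu \leq h := C_\nu\Lambda\log^{10}n/n$, and its error is at most $a_t \leq s_t \leq \rho_P(h)$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:hardness}}

\begin{proof}[Proof of Lemma~\ref{lem:comb}]
Write $p := p_s$, and in this proof let a subscript $u$ in parentheses denote translation, as in $p_{(u)} := p(\cdot - u)$. We first show that $R$ is small after smoothing. Let $f := R * \phi_s = p - q * \phi_s \geq 0$. By convexity and~\eqref{eq:basic},
\[
H^2(q * \phi_s,p) \leq \E H^2(q_{(sG)},p) \leq 2H^2(q,p) + \I_P(s)/2 \leq 2\delta^2.
\]
Since $q * \phi_s \leq p$, we have $f^2/p \leq 4\{p^{1/2} - (q * \phi_s)^{1/2}\}^2$. Therefore
\begin{equation}
\label{eq:f}
\int_\R\frac{f^2}{p} \leq 8\delta^2, \qquad |R| = \int_\R f \leq 3\delta,
\end{equation}
where the second bound follows from the first by Cauchy--Schwarz. In particular, $(2N + 1)|R| < 1$, so the map described after the lemma is well-defined.

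Write $t = z + l_0a$ with $l_0 \in \Z$. Then $|l_0| \leq |t|/a + 1/2$, so $|l_0| \leq N$. Thus $x + z + ja = x + t + la$, where $l := j - l_0$ runs over a subset of $\{-2N,\dotsc,2N\}$ that contains zero. For each $a$, every value of $l$ receives weight $|R|$. Consequently,
\[
Q_t = R_{(t)} + \gamma + \zeta q, \quad\text{where }\zeta := \frac{1 - (2N + 1)|R|}{1 - |R|} \in [1 - 7N\delta,1]
\]
and $\gamma$ is the contribution from $l \neq 0$. Let $U_l$ be the density of $la$. It is uniform on an interval of length at least $s/2$, so $U_l \leq 6\,U_l * \phi_s$. Hence $\gamma$ has a density satisfying
\[
\gamma \leq \sum_{0 < |l| \leq 2N}(R * U_l)_{(t)} \leq 6\sum_{0 < |l| \leq 2N}(f * U_l)_{(t)} = 24N\,\E f_{(u)},
\]
where the expectation is over a random shift $u$ with $|u| \leq |t| + 2Ns \leq 3Ns$. For each such $u$, the triangle inequality, \eqref{eq:basic} and~\eqref{eq:f} yield
\[
H(p + 24Nf_{(u)},p) \leq 2H(p,p_{(u)}) + H(p + 24Nf,p) \leq 3N\delta + 12N\Bigl(\int_\R\frac{f^2}{p}\Bigr)^{1/2} \leq 37N\delta.
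\]
By monotonicity in $\gamma$ and convexity, $H(p + \gamma,p) \leq 37N\delta$. Finally, $P(\cdot - t) = R_{(t)} + q_{(t)}$, and removing the common term $R_{(t)}$ can only increase the distance. Thus
\begin{align*}
H\bigl(Q_t,P(\cdot - t)\bigr) \leq H(\zeta q + \gamma,q_{(t)}) &\leq H(\zeta q,p) + H(p + \gamma,p) + H(p,p_{(t)}) + H(p,q) \\
&\leq (7N\delta + \delta) + 37N\delta + N\delta/4 + \delta \leq 50N\delta. \qedhere
\end{align*}
\end{proof}

To apply Lemma~\ref{lem:comb}, we need measurements of the same hidden vector at many different periods.

\begin{lemma}
\label{lem:period}
Let $a \in [k^{-3/2}/2,k^{-3/2}]$. From an expected $O(k)$ samples of the $\CLWE(k,\sigma)$ alternative with hidden vector $w$, one can generate $\bigl(g,\,(g^\top w + 2\sigma G) \bmod a\bigr)$, where $g \sim N_k(0,I_k)$ and $G \sim N(0,1)$ are independent.
\end{lemma}

\begin{proof}
Let $x := (ka)^{-2} \in [k,4k]$ and $j := \lceil x\rceil$. Summing $j$ samples gives $\bar g \sim N_k(0,jI_k)$ and $(\bar g^\top w + j^{1/2}\sigma G) \bmod 1/k$. Accept this pair with probability $\exp\{-\norm{\bar g}^2(1/x - 1/j)/2\}$, and otherwise repeat. The acceptance probability is $(x/j)^{k/2} \geq (1 + 1/k)^{-k/2} \geq e^{-1/2}$. Given acceptance, $\bar g \sim N_k(0,xI_k)$, and it remains independent of $G$. Dividing both entries by $x^{1/2}$ gives a standard Gaussian vector, period $a$ and noise level $(j/x)^{1/2}\sigma \leq 2\sigma$. We add independent Gaussian noise to make this level exactly $2\sigma$.
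\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $w_1,\dotsc,w_B$ be independent and uniform on the unit sphere in $\R^k$, and let $\beta_0 := rB^{-1/2}(w_1,\dotsc,w_B,0)$. Then $\norm{\beta_0} = r$ and $Y = r\,g^\top w_J + \varepsilon$. Let $N := \lceil 8k^{3/2}(\log n)^{1/2}\rceil$, and choose a minorant $q$ for which the quantity $\delta$ in Lemma~\ref{lem:comb} satisfies $\delta^2 \leq 2\{\I_P(s) + \vartheta_P(s)\}$. By hypothesis, $N\delta(n/B)^{1/2} \leq Cc_0^{1/2}$. In particular, $N\delta \leq 1/100$ for small $c_0$.

\emph{The test.} Choose a level $j$ uniformly from $\{1,\dotsc,B\}$. The hidden vector of the CLWE instance will serve as $w_j$, and we generate the other $w_{j'}$ ourselves. For each observation, draw $J$ and $g'$. If $J \neq j$, simulate the observation from the model. If $J = j$, draw $a$ uniformly from $[s/2,s]$, and apply Lemma~\ref{lem:period} with period $a/r$. After multiplying by $r$, we hold $g$ and $t \bmod a$, where $t := r(g^\top w_j + 2\sigma G)$ and $(g,G)$ is independent of $a$. Generate the response from $(a,\,t \bmod a)$ by Lemma~\ref{lem:comb}. We allow at most $n$ attempts in each use of Lemma~\ref{lem:period}, which suffices except with probability $n(2/5)^n$.

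Round the responses, compute $\tilde\beta$, and let $\tilde w_j \in \R^k$ be $B^{1/2}/r$ times its $j$th block. Finally, take one new CLWE sample $(g,z)$, and reject the null hypothesis with probability
\[
\tfrac{1}{2} + \tfrac{1}{2}\cos\bigl(2\pi k(z - g^\top\tilde w_j)\bigr).
\]
Under the null, the rejection probability is exactly $1/2$. Under the alternative, it is
\begin{equation}
\label{eq:power}
\tfrac{1}{2} + \tfrac{1}{2}\,\E\exp\bigl\{-2\pi^2k^2(\norm{\tilde w_j - w_j}^2 + \sigma^2)\bigr\}.
\end{equation}

\emph{Accuracy of the simulation.} Work under the alternative. Each $t$ is a centred Gaussian variable with variance at most $2r^2$, so all of them satisfy $|t| \leq Ns/2$ except with probability $2n^{-3}$. Condition on $\beta_0$, $j$, the covariates and the values of $t$, and let $n_j$ be the number of observations at level $j$. By Lemma~\ref{lem:comb}, the responses at this level are within total variation distance $50N\delta\,n_j^{1/2}$ of independent variables $t + \varepsilon$ with $\varepsilon \sim P$. Since $\E n_j = n/B$, the mean of this bound is at most $Cc_0^{1/2}$.

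Next, $t + \varepsilon = Y + 2r\sigma G$, where $Y$ is a correctly distributed response. Given $\varepsilon$ and $w_j$, the variable $Y$ is Gaussian with variance $r^2$. The probability that it lies within distance $x$ of $\Delta\Z$ is therefore at most $2x(1/\Delta + 1/r) \leq 4x/\Delta$. Hence rounding $t + \varepsilon$ and rounding $Y$ give the same result for all observations, except with probability $8nr\sigma/\Delta \leq 8c_0$. For small $c_0$ and large $k_0$, the joint distribution of $\beta_0$, $j$ and the rounded data is thus within total variation distance $1/20$ of the ideal one, in which the data follow the regression model and $j$ is independent of everything else.

\emph{The advantage.} Under the ideal distribution, $\norm{\tilde\beta - \beta_0} \leq 4s$ with probability at least $2/5$. On this event,
\[
\frac{1}{B}\sum_{j=1}^B\norm{\tilde w_j - w_j}^2 \leq \frac{16s^2}{r^2} = \frac{16}{k^3}.
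\]
Also $k\sigma \leq c_0$. By Jensen's inequality, the average over $j$ of the exponential in~\eqref{eq:power} is at least $\exp(-32\pi^2/k - 2\pi^2c_0^2) \geq 9/10$ on this event. The advantage is therefore at least $(9/25 - 1/20)/2 > 1/10$.

The test uses polynomially many draws from $P$, from $R/|R|$ and from the density proportional to $q$, including any that $\tilde\beta$ requests. These can be generated in advance, independently of the CLWE instance. Some realisation of them gives at least the average advantage, and we supply it as advice. No computability assumption on $P$ is therefore needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $B := \lfloor d/k\rfloor \geq d/(2k)$ in \emph{(a)} and $B := 1$ in \emph{(b)}. In both cases $\I_P(s) \leq 2B/(nk^4)$. By Lemma~\ref{lem:minorant} with $L = 10\log n$, and because $k/\log^2n \to \infty$,
\[
\I_P(s) + \vartheta_P(s) \leq \frac{CB\log n}{nk^4} + 16n^{-10} \leq \frac{c_0B}{nk^3\log n}
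\]
for large $n$. The same final bound is immediate under the alternative hypothesis on $\I_P(s) + \vartheta_P(s)$. With $\Delta := n^{-\nu-2}$, we have $\Delta \leq r = k^{3/2}s \leq n^\nu$. Thus the conditions of Proposition~\ref{prop:reduction} on $P$ and $\sigma$ hold whenever $\sigma \leq c_0n^{-2\nu-3}$.

Suppose that an efficient estimator has $\Pr(\norm{\tilde\beta - \beta_0}_\Sigma \leq 2s) \geq 1/2$ for all $\beta_0$ with $\norm{\beta_0}_\Sigma \leq n^\nu$. Since $I_d/2 \preceq \Sigma \preceq I_d$, it has $\Pr(\norm{\tilde\beta - \beta_0} \leq 4s) \geq 1/2$ whenever $\norm{\beta_0} = r$. In \emph{(a)}, removing the conditioning from $\mathsf{X}_k$ changes the distribution of the sample by at most $2n\,\Pr(\chi_k^2 > 4k) \leq 2ne^{-k/2} \leq 1/10$. Proposition~\ref{prop:reduction} therefore solves $\CLWE(k,\sigma)$ in time $n^{b+C}$ for every $\sigma \leq c_0n^{-2\nu-3}$. In the setting of~\ref{h1}, $\exp(k^\kappa) \geq \exp(\log^2n)$ exceeds every fixed power of $n$. In the setting of~\ref{h2}, $n \leq k^{1/\epsilon}$. Either way, we have a contradiction for large $n$.
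\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Choose $K > 10/\kappa$, so that $\log^Kn \geq k^5$ for large $n$. The upper bound and the last assertion follow from Theorem~\ref{thm:upper} and Remark~\ref{rem:rounding}. For the lower bound, write $\rho$ for the left-hand side. By~\eqref{eq:radius}, there exists $s \in (\rho/2,\rho]$ with $\I_P(s) \leq d/(nk^5)$, and Theorem~\ref{thm:lower}\emph{(a)} gives $\mathcal{R}_n(P) \geq 2s > \rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planted}]
The distribution $P$ is a symmetric Gaussian scale mixture. In \emph{(a)}, Example~\ref{ex:planted} shows that the critical radius in Theorem~\ref{thm:upper} is zero. In \emph{(b)}, take $s := (d/n)^{1/2}/k^3$. Then~\eqref{eq:planted} gives $\I_P(s) \leq Cd/(nk^6)$, so Theorem~\ref{thm:lower}\emph{(a)} applies. Part \emph{(c)} follows in the same way from Theorem~\ref{thm:lower}\emph{(b)}, with $s := n^{-1/2}/k^3$.
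\end{proof}

\end{document}
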